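\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\def\cF{{\mathcal F}}\def\cL{{\mathcal L}}\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}\def\cT{{\mathcal T}}\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}\def\cY{{\mathcal Y}}\def\cZ{{\mathcal Z}}
\def\fa{{\mathfrak a}}\def\fb{{\mathfrak b}}\def\fp{{\mathfrak p}}
\def\fP{{\mathfrak P}}\def\fS{{\mathfrak S}}
\def\C{{\mathbb C}}\def\F{{\mathbb F}}\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\vf{\mathbf{f}}
\def\vol{\operatorname{vol}}

\begin{document}

\title{Polynomials with a prescribed root field:\\
Prime values and the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a number field $K$, there are about $H^2$ primitive polynomials
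$f\in\Z[t]$ of height at most $H$ with
$$
\Q[t]/(f)\cong K .
$$
The Bateman--Horn conjecture is known for almost all polynomials of a given
degree, but for $K\ne\Q$ this family is much smaller than the exceptional
sets. We use a large sieve for points of small order on a torus to prove the
Bateman--Horn formula for almost all tuples of polynomials, and of binary
forms, with arbitrary prescribed root fields. The length of the sums can be a
power of $H$. We also prove the Hasse principle for almost all
Harpaz--Wittenberg varieties over $\Q$ with any given residue fields and
splitting fields. Finally, we show that the Brauer--Manin obstruction is the
only obstruction to the Hasse principle for almost all generalised Ch\^atelet
surfaces with given root fields, in any degree.
\end{abstract}

\section{Introduction}

\subsection{Previous results}

For an integer $k$ we put $\vartheta(k)=\log|k|$ if $|k|$ is prime, and
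$\vartheta(k)=0$ otherwise. Let $\vf=(f_1,\ldots,f_r)$ be a tuple of distinct
irreducible polynomials in $\Z[t]$ with positive leading coefficients. Bateman
and Horn~\cite{BH} have conjectured that
\begin{equation}
\label{eq:BH}
\sum_{1\le t\le T}\vartheta(f_1(t))\cdots\vartheta(f_r(t))
=(\fS(\vf)+o(1))T,
\qquad
\fS(\vf)=\prod_p\frac{1-\rho(p)/p}{(1-1/p)^{r}},
\end{equation}
where $\rho(p)$ is the number of zeros of $f_1\cdots f_r$ in $\F_p$. This is a
quantitative form of Schinzel's hypothesis, and it is known only for a single
linear polynomial. More is known for binary forms, for instance for one cubic
form~\cite{HBM}, but again only in small degrees.

Skorobogatov and Sofos~\cite{SS} have proved~\eqref{eq:BH} for almost all
tuples of given degrees and of height at most $H$, with $T$ a power of
$\log H$ and with a truncated singular series. Browning, Sofos and
Ter\"av\"ainen~\cite{BST} have reached $T=H^c$, for $c<5/(31d)$ in degree $d$,
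and need to vary only two coefficients; see also~\cite{Diao} for binary forms.
In these results the root field $\Q[t]/(f)$ varies with $f$. Of the roughly
$H^{d+1}$ polynomials of degree $d$, as many as $H^{d+1}(\log H)^{-A}$ may be
exceptional, while only $O(H^2)$ have a given root field. So the question
whether~\eqref{eq:BH} is typically true for the polynomials that define one
given field $K\ne\Q$ is left open.

The same gap appears in the applications to rational points, which go back to
Colliot-Th\'el\`ene and Sansuc~\cite{CTS}. A conjecture of
Colliot-Th\'el\`ene~\cite{CT} predicts that the Brauer--Manin obstruction is
the only obstruction to the Hasse principle for smooth projective rationally
connected varieties. A classical test case is given by the models of
\begin{equation}
\label{eq:Chat}
N_{L/\Q}(w)=c\,f_1(t)\cdots f_r(t)\ne0,
\end{equation}
where $L/\Q$ is cyclic. For quadratic $L$ these are the generalised Ch\^atelet
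surfaces, and the case of total degree $4$ is settled in~\cite{CTSSD}.

Harpaz and Wittenberg~\cite{HW} have reduced the fibration method over the
projective line to the arithmetic of the varieties
\begin{equation}
\label{eq:W}
s\alpha_i+t\beta_i=N_{L_i/K_i}(w_i)\ne0,\qquad i=1,\ldots,r.
\end{equation}
Here $\alpha_i,\beta_i\in K_i$ are given, and the unknowns are $s,t\in\Q$ and
$w_i\in L_i$. The fields $K_i$ are the residue fields of the points with
non-split fibres, and the extensions $L_i/K_i$ split these fibres. The Hasse
principle for~\eqref{eq:W} is known when all $K_i=\Q$, see~\cite{BM}, when
$\sum[K_i:\Q]\le2$, and in some further special configurations; we refer
to~\cite{AW,HWW} for the present state of the method. On average, the Hasse
principle holds for almost all norm form equations~\cite{BST,Diao} and for
almost all conic bundles~\cite{FS}. Once again the average is over the
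coefficients, and the varieties with given fields $K_i\ne\Q$ have density
zero.

\subsection{Our results}

We fix arbitrary number fields $K_1,\ldots,K_r$ and average only over the
polynomials with these root fields. Theorem~\ref{thm:poly}
gives~\eqref{eq:BH}, with the full singular series, for almost all such tuples
and for $T$ up to a power of $H$. Theorem~\ref{thm:form} is the analogue for
binary forms, in the range $T\le H^{1/d-\eps}$, where $d$ is the largest
degree.

We then turn to rational points. By Theorem~\ref{thm:W}, almost all
varieties~\eqref{eq:W} satisfy the Hasse principle. There is no condition on
$r$, on the fields $K_i$ or on the extensions $L_i/K_i$, which need not be
abelian or even normal. Theorem~\ref{thm:Chat} shows that the Brauer--Manin
obstruction decides the solubility of almost all equations~\eqref{eq:Chat}
with given root fields.

As in~\cite{BST,SS}, we estimate a second moment. From~\cite{BST} we also take
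the plan of comparing the primes with a sieve model, and of reducing the
second moment to distribution in progressions. However, the coefficients of
our polynomials satisfy nonlinear conditions and cannot serve as variables.
Instead, we write $f(t)$ as the norm of $\alpha+t\beta$ and work in a lattice
in $K$. There a polynomial becomes a line, and two points on a random line are
independent except for one congruence modulo a rational integer. Rational
integers are a sparse set of moduli in $K$, and we average over them by a
large sieve inequality adapted to this set. Since the primes are found in $K$
rather than in $\Q$, we can also prescribe their splitting in any extension
of $K$.

\subsection{Notation}
\label{sec:not}

The letter $p$ is reserved for primes, and $k\sim Q$ stands for $Q<k\le2Q$.
The parameter $H$ is large, $A>0$ is arbitrary but fixed, and
$$
\cL=\log H,\qquad z=\exp(\cL^{1/4}).
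$$
Constants implied by $O$, $\ll$ and $\asymp$ may depend on $A$, on $\eps$ and
on all fixed data, such as fields, ideals and finite sets of places.

We put $n_i=[K_i:\Q]$, $n=n_1+\cdots+n_r$, $n_*=\max n_i$ and
$E=K_1\times\cdots\times K_r$. The height of a polynomial is the largest
absolute value of its coefficients. Let $\cF(H)$ be the set of tuples $\vf$ of
primitive polynomials in $\Z[t]$, of height at most $H$ and with positive
leading coefficients, such that $\Q[t]/(f_i)\cong K_i$ for every $i$.

Given nonzero integral ideals $\fa_i$ of $K_i$, we fix a basis of each and
identify $\fa=\fa_1\times\cdots\times\fa_r$ with $\Z^n$. Let $\cP(\fa,H)$ be
the set of pairs $(\alpha,\beta)\in\fa^2$ such that, for every $i$, the
coordinates of $\alpha_i$ and $\beta_i$ are at most $H^{1/n_i}$ in absolute
value. Thus $\#\cP(\fa,H)\asymp H^{2r}$.

\section{Preparations}

\subsection{Polynomials and pairs}

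\begin{lemma}
\label{lem:param}
We have $\#\cF(H)\asymp H^{2r}$. There are a constant $c_0$ and a finite list
of lattices $\fa$ such that every $\vf\in\cF(H)$ has the form
\begin{equation}
\label{eq:param}
f_i(t)=\pm N_{K_i/\Q}(\alpha_i+t\beta_i)/N\fa_i,\qquad i=1,\ldots,r,
\end{equation}
where $\fa$ is in the list, $(\alpha,\beta)\in\cP(\fa,c_0H)$, and
$\alpha_i,\beta_i$ generate $\fa_i$.
\end{lemma}

\begin{proof}
We can assume that $r=1$. The height, relative to $K_1$, of a generator of
$K_1$ is the Mahler measure of its minimal polynomial, and this is comparable
with the height of the polynomial. By Schanuel's theorem~\cite{Sch}, there are
$\asymp H^2$ elements of $K_1$ of relative height at most $H$, and $O(H)$ of
them lie in proper subfields. This gives the first claim.

Write a root of $f_1$ as $-\alpha/\beta$, where $\alpha,\beta$ generate one of
a fixed set of representatives $\fa$ of the ideal classes. Gauss's lemma
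gives~\eqref{eq:param}. Hence
$\prod_\sigma\max\{|\sigma\alpha|,|\sigma\beta|\}\ll H$, the product being
over all embeddings. After multiplying $\alpha$ and $\beta$ by a suitable
unit, all factors are of the same order of magnitude.
\end{proof}

\subsection{Large sieve for points of small order}

Let $B\subseteq\R^n$ be a box of volume $|B|$ whose sides are parallel to the
axes and have length at least $Y\ge1$. For $g:\Z^n\to\C$ with $|g|\le1$ we
put
$$
\widehat g(\xi)=\sum_{x\in B}g(x)\exp(2\pi i\,\xi\cdot x),\qquad
V(B,d)=\sum_{a\in(\Z/d\Z)^n}
\Bigl|\sum_{\substack{x\in B\\ x\equiv a\bmod d}}g(x)\Bigr|^2 .
$$
Let $\Xi_q$ be the set of points of exact order $q$ in $(\R/\Z)^n$. Large
sieve inequalities for these points have been studied by
Gallagher~\cite{Gal} and Zhao~\cite{Zhao}. We need one which remains useful
when $q$ is almost as large as $Y$, and we include its proof.

\begin{lemma}
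\label{lem:LS}
For $1\le R\le Y$ we have
$$
\sum_{q\sim R}\sum_{\xi\in\Xi_q}|\widehat g(\xi)|^2\ll(1+R^2/Y)|B|^2 .
$$
\end{lemma}

\begin{proof}
We use the distance $\|\cdot\|$ on the torus induced by the maximum norm. Any
finite subgroup $\Gamma$ of the torus satisfies
\begin{equation}
\label{eq:subgp}
\#\{\gamma\in\Gamma:\ \|\gamma\|\le\eta\}\ll1+\eta\,\#\Gamma .
\end{equation}
Indeed, we can assume that $\eta<1/8$ and that the set on the left has a
nonzero element. Some multiple $\gamma$ of this element satisfies
$3\eta\le\|\gamma\|\le4\eta$. Then the translates of the set by $j\gamma$,
$0\le j\le1/(8\eta)$, are disjoint, and~\eqref{eq:subgp} follows.

Fix $\xi_0\in\Xi_{q_0}$ with $q_0\sim R$. If $\xi\in\Xi_q$, $q\sim R$ and
$\|\xi-\xi_0\|\le1/Y$, then $\|q\xi_0\|\le2R/Y$. We apply~\eqref{eq:subgp} to
the group generated by $\xi_0$, and see that there are $O(1+R^2/Y)$ such $q$.
Each of them gives $O(1)$ points $\xi$, since $R\le Y$. So all our points can
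be split into $O(1+R^2/Y)$ classes, in each of which the mutual distances
exceed $1/Y$. By the large sieve in several variables~\cite[Theorem~1]{Hux},
each class contributes $O(|B|\sum_{x\in B}|g(x)|^2)=O(|B|^2)$.
\end{proof}

\begin{lemma}
\label{lem:BDH}
Let $Q\ge1$ and suppose that
\begin{equation}
\label{eq:hyp}
\Bigl|\sum_{\substack{x\in B\\ x\equiv a\bmod q}}g(x)\Bigr|\le\Delta|B|
\qquad\text{for all } q\le Q \text{ and all } a .
\end{equation}
Then for $1\le D\le Y$ we have
$$
\sum_{d\le D}d^nV(B,d)\ll D|B|^2\left(Q^{2n}\Delta^2+Q^{-1}+D/Y\right).
$$
\end{lemma}

\begin{proof}
By Parseval's identity,
$d^nV(B,d)=\sum_{q\mid d}\sum_{\xi\in\Xi_q}|\widehat g(\xi)|^2$. So the sum is
at most
$$
D\sum_{q\le D}\frac1q\sum_{\xi\in\Xi_q}|\widehat g(\xi)|^2 .
$$
For $q\le Q$ the inner sum is at most $q^nV(B,q)\le q^{2n}\Delta^2|B|^2$. For
$q>Q$ we use Lemma~\ref{lem:LS} on dyadic intervals.
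\end{proof}

\subsection{Sums along random lines}

We consider sets $\cT\subseteq\Z^2$ of two kinds, each with its own
parameter $D$:
\begin{itemize}
\item[(I)] $\cT\subseteq\{(1,t):\ t\sim T\}$, and $D=T$;
\item[(II)] $\cT\subseteq\{(s,t):\ \gcd(s,t)=1,\ \max\{|s|,|t|\}\sim T\}$, and
$D=T^2$.
\end{itemize}

\begin{lemma}
\label{lem:lines}
Let $8\le Q\le T$ and $Z_1,\ldots,Z_n\ge TQ^3$, and put $\cZ=Z_1\cdots Z_n$.
Suppose that $|g|\le1$, and that~\eqref{eq:hyp} holds for every box
$B\subseteq\prod_j[-4TZ_j,4TZ_j]$ with sides $Y_j=DZ_j/(TQ^2)$. Then
$$
\sum_{\alpha,\beta}\Bigl|\sum_{(s,t)\in\cT}g(s\alpha+t\beta)\Bigr|^2
\ll\cZ^2D^2\left(Q^{-1}+Q^{2n}\Delta^2\right),
$$
where $\alpha$ and $\beta$ run through $\Z^n\cap\prod_j[-Z_j,Z_j]$.
\end{lemma}

\begin{proof}
We open the square. For $(s,t),(s',t')\in\cT$ we have to estimate
\begin{equation}
\label{eq:corr}
\sum_{\alpha,\beta}g(x)\overline{g(y)},\qquad
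x=s\alpha+t\beta,\quad y=s'\alpha+t'\beta .
\end{equation}
Put $d=|st'-s't|$, so that $d\le8D$. Two solutions $(s',t')$ with the same
$(s,t)$ and the same determinant differ by a multiple of $(s,t)$. Since
$\#\cT\ll D$, each value of $d$ occurs $O(D)$ times. In particular, the terms
with $d\le D/Q$ contribute $O(\cZ^2D^2/Q)$.

Now let $d>D/Q$. A unimodular change of the variables $\alpha,\beta$ takes
$(s,t)$ to $(1,0)$ and $(s',t')$ to some $(c,\pm d)$ with $\gcd(c,d)=1$.
Therefore $(\alpha,\beta)\mapsto(x,y)$ is a bijection of $\Z^{2n}$ onto the
lattice $y\equiv cx\pmod d$. Let $\Pi$ be the image of the real box
$\prod_j[-Z_j,Z_j]^2$ under this map. We tile $\R^n$ by boxes with sides $Y_j$
and volume $\cY=Y_1\cdots Y_n$. A pair of tiles $(B,B')$ is called
\emph{inner} if $B\times B'\subseteq\Pi$.

The inverse map has coefficients $O(T/d)$. So if $(x,y)\in\Pi$ is not in an
inner pair, then for some $j$ the $j$th coordinate of $\alpha$ or $\beta$ is
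within $O(TY_j/d)=O(Z_j/Q)$ of $\pm Z_j$. Such terms contribute $O(\cZ^2/Q)$
to~\eqref{eq:corr}, which is acceptable.

Since $c$ is invertible modulo $d$, the Cauchy inequality shows that an inner
pair contributes at most $V(B,d)+V(B',d)$. Furthermore,
$$
ty-t'x=\pm d\alpha,\qquad sy-s'x=\pm d\beta,
$$
and $\max\{|s|,|t|\}>T$. Hence, for $x$ in a given tile, the $j$th coordinate
of $y$ lies in an interval of length $O(dZ_j/T+Y_j)=O(dZ_j/T)$. The same holds
with $x$ and $y$ interchanged. So each tile occurs in
$O(d^n\cZ/(T^n\cY))$ inner pairs. All these tiles lie in
$\prod_j[-4TZ_j,4TZ_j]$, and thus there are $O(T^n\cZ/\cY)$ of them.

We now sum over $(s,t)$ and $(s',t')$. As $Y_j\ge DQ\ge8D$,
Lemma~\ref{lem:BDH} bounds the total contribution of the inner pairs by
$$
\ll D\,\frac{\cZ}{T^n\cY}\sum_B\sum_{d\le8D}d^nV(B,d)
\ll\cZ^2D^2\left(Q^{2n}\Delta^2+Q^{-1}\right),
$$
as required.
\end{proof}

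\subsection{Sifted points and zeros of Hecke $L$-functions}

We use the fundamental lemma of the sieve in the following form.

\begin{lemma}
\label{lem:FL}
Let $B\subseteq\R^m$ be a convex set of diameter $O(Y)$, where
$\log Y\gg\cL^{1/2}$, and let $q\le\cL^A$. For each $p\le z$ with $p\nmid q$,
let a subset of $\F_p^m$ of density $\omega_p$ be given, where $\omega_p<1$ and
$\omega_p\le n/p$. Then the number of integer points of $B$ which lie in a
given class modulo $q$ and avoid all these subsets is
$$
\frac{\vol B}{q^m}\prod_{p\le z,\ p\nmid q}(1-\omega_p)+O(Y^m\cL^{-A}).
$$
\end{lemma}

\begin{proof}
A class modulo $dq$ has $(dq)^{-m}\vol B+O(Y^{m-1})$ points in $B$. We
apply~\cite[Fundamental Lemma~6.3]{IK} with level $Y^{1/(2m+2)}$. The
remainders add up to $O(Y^{m-1/2})$, and the main term has relative error
$O(\exp(-c\cL^{1/4}))$ for some $c>0$.
\end{proof}

By a Hecke character we mean a unitary character $\psi$ of the idele class
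group that is trivial on the diagonally embedded positive reals. Let
$\|\psi\|$ be the norm of its derivative at the identity, that is, the size of
its archimedean parameters. We write $\zeta(s,\psi)$ for its primitive
$L$-function.

\begin{lemma}
\label{lem:zeros}
For every number field $L$ there is $\delta_0>0$ such that, for
$q\le(\log y)^A$ and $V=y^{\delta_0}$,
$$
\sum_{\psi}\sum_{|\Im\varrho|\le V}y^{\Re\varrho-1}
\ll\exp\left(-(\log y)^{1/4}\right).
$$
Here $\psi$ runs through the Hecke characters of $L$ with conductor dividing
$q$ and $\|\psi\|\le V$, and $\varrho$ through the nontrivial zeros of
$\zeta(s,\psi)$.
\end{lemma}

\begin{proof}
By the density theorem of Thorner and Zaman~\cite[Theorem~1.2]{TZ}, the number
of these zeros with $\Re\varrho>\sigma$ is $O((qV)^{c(1-\sigma)})$, where $c$
depends on $L$. For small $\delta_0$ this is $O(y^{(1-\sigma)/2})$. By
Coleman's zero-free region~\cite[Theorem~2]{Col},
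$$
1-\Re\varrho\gg\left(\log q+(\log V)^{2/3}(\log\log V)^{1/3}\right)^{-1},
$$
except possibly for real zeros of real characters. For those, Siegel's theorem
over $L$ gives $1-\varrho\gg q^{-\eps}$, see~\cite{Mit}. So
$1-\Re\varrho\ge(\log y)^{-7/10}$ for large $y$, and partial summation
finishes the proof.
\end{proof}

\subsection{Prime elements with a splitting condition}
\label{sec:primes}

Let $K$ be a number field of degree $m\le n$, and let $\kappa$ be the residue
of its Dedekind zeta function at $1$. We put
$$
c_K(z)=\frac1\kappa\prod_{p\le z}\prod_{\fp\mid p}(1-1/N\fp)^{-1}\asymp\log z .
$$
Let $L/K$ be a finite extension. Let $C$ be a coset of an open subgroup $\cV$,
of index $h$, in the idele class group of $L$. Then $N_{L/K}C$ is a coset of
the open subgroup $N_{L/K}\cV$ in the idele class group of $K$, and we denote
the index of this subgroup by $h'$. Choose an integer $q_0\ge1$ such that both
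subgroups contain the classes of all unit ideles congruent to $1$ modulo
$q_0$. We represent an ideal coprime to $q_0$ by an idele which generates it
and has component $1$ at the places above $q_0$ and $\infty$. So it makes
sense to say that such an ideal lies in $C$, or in $N_{L/K}C$.

Fix a nonzero ideal $\fb$ of $K$. For $x\in\fb$ we define
$$
\lambda(x)=\sum_{\substack{\fP\in C\\ N_{L/K}\fP=x\fb^{-1}}}\log N\fP ,
$$
where $\fP\nmid q_0$ runs through the prime ideals of $L$ whose absolute norm
is prime. We also put $\lambda^\sharp(x)=h'c_K(z)/h$ if $x\fb^{-1}$ is coprime
to all $p\le z$ and lies in $N_{L/K}C$, and $\lambda^\sharp(x)=0$ otherwise.

The next lemma is a theorem of Hoheisel type, close to results of
Mitsui~\cite{Mit} and Duke~\cite{Duke}. We prove it because we need small
regions, growing moduli and the splitting condition at the same time.

\begin{lemma}
\label{lem:PNT}
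There is $\delta_1>0$ with the following property. Let $\log X\asymp\cL$ and
$X^{1-\delta_1}\le Y\le X$. Let $B\subseteq K\otimes\R$ be a convex set of
diameter $O(Y)$ whose points have size $O(X)$. Then for $q\le\cL^A$ and
$a\in\fb$ we have
$$
\sum_{\substack{x\in B\\ x\equiv a\bmod q\fb}}
\left(\lambda(x)-\lambda^\sharp(x)\right)\ll Y^m\cL^{-A}.
$$
\end{lemma}

\begin{proof}
We can assume that $q_0\mid q$ and $a\ne0$. Put $\eta=X^{-2\delta_1}$. Only
$O(\eta XY^{m-1})=O(Y^mX^{-\delta_1})$ lattice points are within $O(\eta X)$
of the boundary of $B$, or lie in $B$ and have a conjugate of size
$O(\eta X)$. Since $\lambda,\lambda^\sharp\ll\cL$, these points are
negligible. If $a\fb^{-1}$ is not coprime to $q$, then both functions vanish
at the remaining points. So we assume that it is coprime to $q$.

Let $G$ be the idele class group of $K$ modulo the finite unit ideles
congruent to $1$ modulo $q$. We write $[\mathfrak c]\in G$ for the class of an
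ideal coprime to $q$, and $\iota:(K\otimes\R)^*\to G$ for the natural map,
which is a local isomorphism. Let $|g|$ be the reciprocal of the idele norm,
so that $|[\mathfrak c]|=N\mathfrak c$. For $x\in(K\otimes\R)^*$ put
$g_x=[a\fb^{-1}]\,\iota(a/x)$. By the definition of $G$, an integral ideal
$\mathfrak c$ coprime to $q$ satisfies
\begin{equation}
\label{eq:dict}
[\mathfrak c]=g_x\quad\Longleftrightarrow\quad
x\in a+q\fb\ \text{ and }\ \mathfrak c=x\fb^{-1}.
\end{equation}
Let $\epsilon(x)=1$ if $g_x\in N_{L/K}C$, and $\epsilon(x)=0$ otherwise. This
depends only on the signs of $x$ at the real places.

We first count primes near a point $\xi\in B$ all of whose conjugates are at
least $\eta X$ in absolute value. Put $y=|N\xi|/N\fb$, so that
$y\gg X^{1/2}$. Fix a nonzero smooth function $\phi_0\ge0$ of compact support
on $K\otimes\R$. Let $\phi(u)=\phi_0(\eta^{-1}\log u)$ for $u$ near $1$, and
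$\phi(u)=0$ elsewhere. Define $\Phi$ on $G$ by $\Phi(g_x)=\phi(x/\xi)$ for
$x/\xi$ near $1$, and by zero elsewhere. By~\eqref{eq:dict},
\begin{equation}
\label{eq:smooth}
\sum_{x\equiv a\bmod q\fb}\lambda(x)\phi(x/\xi)
=\sum_{\fP^k\in C,\ \fP\nmid q}\Phi([N_{L/K}\fP^k])\log N\fP+O(y^{1/2}\cL),
\end{equation}
where all powers of prime ideals are now included.

The group $G$ is the product of a compact group and the positive reals. We
give it the measure $dg$ that is the product of the probability Haar measure
and $d|g|/|g|$. For a Hecke character $\chi$ of $G$ let
$$
\widetilde\Phi(\chi,s)=\int_G\Phi(g)\overline\chi(g)|g|^s\,dg .
$$
The formula for the volume of the idele classes of norm
one~\cite[Theorem~4.3.2]{Tate} gives
$$
I=\widetilde\Phi(1,1)=\frac1{\kappa\varphi_K(q)}\int\phi(x/\xi)\,dx
\asymp\frac{y\eta^m}{\varphi_K(q)},
$$
where $\varphi_K$ is the Euler function of $K$, and $dx$ is the Lebesgue
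measure for which $\fb$ has covolume $1$. For bounded $\Re s$ and any fixed
$j$, integration by parts gives
\begin{equation}
\label{eq:decay}
\widetilde\Phi(\chi,s)\ll I\,y^{\Re s-1}(1+\eta\|\chi\|+\eta|s|)^{-j}.
\end{equation}
By Fourier inversion, the sum on the right of~\eqref{eq:smooth} equals
$$
\frac1h\sum_\omega\overline\omega(C)\sum_\chi\frac1{2\pi i}\int_{\Re s=2}
-\frac{\zeta_q'}{\zeta_q}\bigl(s,\omega\cdot(\chi\circ N_{L/K})\bigr)\,
\widetilde\Phi(\chi,s)\,ds .
$$
Here $\omega$ runs through the characters trivial on $\cV$, and the index $q$
indicates that the Euler factors above $q$ are omitted.

We restore these factors, estimate their contribution on the line $\Re s=1/2$,
and move the remaining integral to $\Re s=-1/4$. For $V\ge1$ there are
$O((qV)^m)$ characters $\chi$ with $\|\chi\|\le V$. So by~\eqref{eq:decay},
the Euler factors, the trivial zeros and the new integrals contribute
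$O(Iy^{-1/2}(q/\eta)^{m+2})$. The nontrivial zeros with
$\|\chi\|+|\Im\varrho|>\eta^{-2}$ contribute $O(I\eta)$, as we see by taking
$j$ large. If $\delta_1$ is small, the other zeros are covered by
Lemma~\ref{lem:zeros}. A pole at $s=1$ occurs once for each of the $h'$
characters $\chi$ trivial on $N_{L/K}\cV$. By orthogonality, the poles
contribute $h'\epsilon(\xi)I/h$. Altogether, for small $\delta_1$,
\begin{equation}
\label{eq:local}
\sum_{x\equiv a\bmod q\fb}\lambda(x)\phi(x/\xi)
=\left(\frac{h'}h\epsilon(\xi)+O(\cL^{-A})\right)
\frac1{\kappa\varphi_K(q)}\int\phi(x/\xi)\,dx .
\end{equation}

We integrate~\eqref{eq:local} over all the points $\xi$ considered above, with
respect to the multiplicative Haar measure for which $\phi$ has integral $1$.
The resulting weight of $x$ lies in $[0,1]$. It agrees with the indicator
function of $B$ outside the negligible region described at the start. Hence
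$$
\sum_{\substack{x\in B\\ x\equiv a\bmod q\fb}}\lambda(x)
=\frac{h'}{h\kappa\varphi_K(q)}\int_B\epsilon(x)\,dx+O(Y^m\cL^{-A}).
$$
Finally, up to a set of measure zero, the part of $B$ where $\epsilon=1$ is a
union of at most $2^m$ convex sets. To each of them we apply
Lemma~\ref{lem:FL} with $1-\omega_p=\prod_{\fp\mid p}(1-1/N\fp)$. This gives
the same formula for $\lambda^\sharp$.
\end{proof}

We return to the fields $K_1,\ldots,K_r$. For each $i$ we fix an extension
$L_i/K_i$, a coset $C_i$ and an ideal $\fb_i\subseteq\fa_i$. We extend the
corresponding functions $\lambda_i$ and $\lambda_i^\sharp$ by zero from
$\fb_i$ to $\fa_i$, and for $x\in\fa$ we put
$$
\Lambda(x)=\prod_{i=1}^r\lambda_i(x_i),\qquad
\Lambda^\sharp(x)=\prod_{i=1}^r\lambda_i^\sharp(x_i).
$$

\begin{lemma}
\label{lem:main}
There is $\delta>0$ with the following property. Let
$T\ge\exp(\cL^{1/2}/2)$. Suppose that either $\cT$ is of kind {\rm(I)} and
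$T\le H^\delta$, or $\cT$ is of kind {\rm(II)} and $T\le H^{1/n_*-\eps}$ for a
fixed $\eps>0$. Then
$$
\Bigl|\sum_{(s,t)\in\cT}(\Lambda-\Lambda^\sharp)(s\alpha+t\beta)\Bigr|
\le D\cL^{-A}
$$
for all but $O(H^{2r}\cL^{-A})$ pairs $(\alpha,\beta)\in\cP(\fa,H)$.
\end{lemma}

\begin{proof}
In Lemma~\ref{lem:lines} we take $Z_j=H^{1/n_i}$ for the coordinates of
$\fa_i$, and $Q=\cL^{3A+2r}$. On the relevant box we put
$g=c\cL^{-r}(\Lambda-\Lambda^\sharp)$ with a small constant $c>0$.

The sums of $\Lambda$ and $\Lambda^\sharp$ over a box and a residue class are
products of $r$ sums, one for each field. Also, a class modulo $q\fa_i$ meets
$\fb_i$ in $O(1)$ classes modulo $q\fb_i$. We compare the $i$th factors by
Lemma~\ref{lem:PNT} with $X=TH^{1/n_i}$. We have $Y=X/(TQ^2)$ for kind~(I) and
$Y=X/Q^2$ for kind~(II), so the lemma applies if $\delta$ is small. Its saving
is an arbitrary power of $\cL$, and thus~\eqref{eq:hyp} holds with
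$\Delta=Q^{-n-1}$. Lemma~\ref{lem:lines} now bounds the second moment of our
sums by $O(H^{2r}D^2\cL^{-3A})$, and Chebyshev's inequality gives the result.
\end{proof}

\subsection{Local classes}

For a place $v$ of $\Q$ put $E_v=E\otimes\Q_v$. We call
$(\alpha,\beta)\in E_v^2$ \emph{separable} if the binary form
$N_{E_v/\Q_v}(s\alpha+t\beta)$ is nonzero and has no repeated factor. For a
fixed integer $e\ge1$, let $R_v(\alpha,\beta)$ be the set of classes in the
finite group $E_v^*/E_v^{*e}$ which contain an element $s\alpha+t\beta$ with
$s,t\in\Q_v$.

\begin{lemma}
\label{lem:classes}
The set $R_v(\alpha,\beta)$ is locally constant on the separable pairs.
\end{lemma}

\begin{proof}
The classes are open, so a class attained at one pair is attained at all
nearby pairs. Conversely, let a class be attained along a sequence of pairs
converging to a separable $(\alpha,\beta)$. We scale the corresponding points
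$(s,t)$ by $e$th powers and pass to a subsequence, so that they converge to
some $(s,t)\ne(0,0)$. Write $E_v$ as a product of fields. Every nonzero
component of $s\alpha+t\beta$ lies in the required class. By separability, at
most one component vanishes, and it belongs to a factor $\Q_v$. A small change
of $(s,t)$ gives this component any sufficiently small value, in particular
one in the required class.
\end{proof}

\section{Main Results}

\subsection{Prime values of polynomials}

\begin{theorem}
\label{thm:poly}
For any number fields $K_1,\ldots,K_r$ there is $\delta>0$ with the following
property. If $\exp(\cL^{1/2})\le T\le H^\delta$, then
$$
\sum_{1\le t\le T}\vartheta(f_1(t))\cdots\vartheta(f_r(t))
=\fS(\vf)T+O(T\cL^{-A})
$$
for all but $O(\#\cF(H)\cL^{-A})$ tuples $\vf\in\cF(H)$.
\end{theorem}

\begin{proof}
We discard the $O(H^{2r-2})$ tuples with two equal entries. By
Lemma~\ref{lem:param}, it is enough to treat the tuples~\eqref{eq:param} for
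one lattice $\fa$. We take $L_i=K_i$ and $\fb_i=\fa_i$, and let $C_i$ be the
whole idele class group. Then
$\lambda_i(\alpha_i+t\beta_i)=\vartheta(f_i(t))$.

The terms with $t\le T\cL^{-A-r}$ are negligible. We split the others into
$O(\log\cL)$ dyadic intervals and apply Lemma~\ref{lem:main} to each. Outside
an admissible exceptional set, this replaces $\Lambda$ by $\Lambda^\sharp$. By
Lemma~\ref{lem:FL},
$$
\sum_{1\le t\le T}\Lambda^\sharp(\alpha+t\beta)=\fS_zT+O(T\cL^{-A}),\qquad
\fS_z=\prod_{i=1}^rc_{K_i}(z)\prod_{p\le z}\left(1-\frac{\rho(p)}p\right).
$$
This also holds if $\rho(p)=p$ for some $p$, since then $p\le n$, and the sum,
$\fS_z$ and $\fS(\vf)$ all vanish.

By the Mertens theorem for number fields,
$c_{K_i}(z)\prod_{p\le z}(1-1/p)\to1$. So for fixed $\vf$ we have
$\fS_z\to\fS(\vf)$ as $z\to\infty$. The factor of $\fS_z$ at $p$ is
$$
\left(1-\frac{\rho(p)}p\right)
\prod_{i=1}^r\ \prod_{\fp\mid p\text{ in }K_i}(1-1/N\fp)^{-1}=1+O(1/p).
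$$
Suppose that $p$ divides neither the leading coefficient nor the discriminant
of $f_1\cdots f_r$, which excludes $O(\cL)$ primes. Then $\rho(p)$ is the
total number of ideals of norm $p$ in the fields $K_i$, and the factor is
$1+O(1/p^2)$. Therefore $\fS(\vf)=\fS_z(1+O(\cL/z))$, and the theorem follows.
\end{proof}

If $f_1\cdots f_r$ has no fixed prime divisor, then $\fS_z\gg\cL^{-n}$. Thus
we obtain Schinzel's hypothesis on average.

\begin{cor}
\label{cor:Schinzel}
For all but $O(\#\cF(H)\cL^{-A})$ tuples $\vf\in\cF(H)$, either
$f_1\cdots f_r$ has a fixed prime divisor, or there are at least
$H^{\delta/2}$ positive integers $t$ for which all $|f_i(t)|$ are prime.
\end{cor}

\subsection{Prime values of binary forms}

For $\vf\in\cF(H)$ we put $F_i(s,t)=s^{n_i}f_i(t/s)$ and
$$
\fS^*(\vf)=\prod_p\frac{1-\rho^*(p)/p^2}{(1-1/p)^r},
$$
where $\rho^*(p)$ is the number of zeros of $F_1\cdots F_r$ in $\F_p^2$.

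\begin{theorem}
\label{thm:form}
Let $\eps>0$ be fixed and $\exp(\cL^{1/2})\le T\le H^{1/n_*-\eps}$. Then
$$
\sum_{1\le s,t\le T}\vartheta(F_1(s,t))\cdots\vartheta(F_r(s,t))
=\fS^*(\vf)T^2+O(T^2\cL^{-A})
$$
for all but $O(\#\cF(H)\cL^{-A})$ tuples $\vf\in\cF(H)$.
\end{theorem}

\begin{proof}
We make the same choices as in the proof of Theorem~\ref{thm:poly}. We first
remove the points with $k=\gcd(s,t)>1$. If $\Lambda(s\alpha+t\beta)\ne0$ at
such a point, then $n_1=1$ and $F_1(s/k,t/k)=\pm1$, which leaves $O(T\cL)$
points. If $\Lambda^\sharp(s\alpha+t\beta)\ne0$, then $k>z$, which leaves
$O(T^2/z)$ points. So these points are negligible for both functions.

We split the coprime points dyadically according to $\max\{s,t\}$, and apply
Lemma~\ref{lem:main} to sets of kind~(II). Lemma~\ref{lem:FL} with $m=2$ then
gives the main term $\fS_zT^2$, with $\rho^*(p)/p^2$ in place of $\rho(p)/p$.
Apart from the same $O(\cL)$ primes as before, we have
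$\rho^*(p)=1+(p-1)\rho(p)$. So the product is completed in the same way.
\end{proof}

\subsection{Harpaz--Wittenberg varieties}

We now fix arbitrary finite extensions $L_i/K_i$. By Chevalley's
theorem~\cite[Th\'eor\`eme~1]{Chev}, there is an integer $q_1\ge1$ such that,
for each $i$, every unit of $K_i$ congruent to $1$ modulo $q_1$ is an
$[L_i:K_i]$th power.

Let $S$ be a finite set of places of $\Q$. We call $S$ \emph{large} if it
contains $\infty$, the primes $p\le n$, the prime divisors of
$q_1N\fa_1\cdots N\fa_r$, and the primes that ramify in some $L_i$. A pair
$(\alpha,\beta)\in\fa^2$ is \emph{$S$-coprime} if, for each $i$, every prime
ideal dividing both $\alpha_i$ and $\beta_i$ lies above $S$. Both of our
applications come from the following statement.

\begin{theorem}
\label{thm:approx}
Let $S$ be large, and let $e$ be a positive multiple of all the degrees
$[L_i:K_i]$. Then all but $o(H^{2r})$ of the $S$-coprime pairs
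$(\alpha,\beta)\in\cP(\fa,H)$ have the following property.

Suppose that for each $v\in S$ we are given $s_v,t_v\in\Q_v$ such that
$x_v=s_v\alpha+t_v\beta$ lies in $E_v^*$ and is a norm from
$\prod_iL_i\otimes\Q_v$. Then there are $s,t\in\Q$, $s\ne0$, such that
$x=s\alpha+t\beta$ satisfies:
\begin{itemize}
\item[\rm(a)] $x/x_v\in E_v^{*e}$ for every $v\in S$;
\item[\rm(b)] away from $S$, each $x_i$ generates a prime ideal of prime norm;
\item[\rm(c)] each $x_i$ is the norm of an element of $L_i$.
\end{itemize}
\end{theorem}

\begin{proof}
We map $\cP(\fa,H)$ to
$$
\Omega=[-1,1]^{2n}\times\prod_{p\in S}(\fa\otimes\Z_p)^2,
$$
dividing $\alpha_i$ and $\beta_i$ by $H^{1/n_i}$ at the real place. This
scaling does not change $R_\infty$, and the images become equidistributed as
$H\to\infty$. The points that are separable at all $v\in S$ form an open set
of full measure. We exhaust it by compact sets. Thus it is enough to treat the
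pairs in some neighbourhood of any one separable point
$(\alpha^0,\beta^0)\in\Omega$. By Lemma~\ref{lem:classes}, we can assume that
the sets $R_v$ are constant there. Both the hypothesis and the conclusion
depend on the $x_v$ only through their classes modulo $e$th powers. So we can
also fix these classes.

Choose points $(s_v,t_v)$ for which $x^0=(s_v\alpha^0+t_v\beta^0)_{v\in S}$
lies in the fixed classes. Write $x_i^0=N_{L_i/K_i}(u_i)$, and regard $u_i$ as
an idele of $L_i$ with component $1$ away from $S$. Let $\cU_i$ be the group
of elements of $\prod_{v\in S}(L_i\otimes\Q_v)^*$ which are positive at the
real places and are units congruent to $1$ modulo $q_1$ at the finite places.
Let $\cV_i$ be the subgroup of the idele class group generated by $\cU_i$ and
the unit ideles away from $S$, and put $C_i=u_i^{-1}\cV_i$. Since $L_i/K_i$ is
unramified away from $S$, the integer $q_0$ of Section~\ref{sec:primes} can be
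composed of the primes in $S$.

Let $k$ be the positive rational $S$-unit for which $(s_p,t_p)/k$ is a
primitive vector of $\Z_p^2$ for every $p\in S$. The groups
$N_{L_i/K_i}\cU_i$ and $E_v^{*e}$ are open, and they contain the positive
reals at infinity. Hence we can find a smaller neighbourhood of
$(\alpha^0,\beta^0)$, an integer $M$ whose prime divisors are the primes in
$S$, a primitive class $(s_0,t_0)$ modulo $M$, and a square
$$
\cR\subseteq\{(s,t)\in\R^2:\ 1<\max\{|s|,|t|\}<2,\ s\ne0\}
$$
with the following property. For every pair in the neighbourhood, every $T>0$
and every integer point
\begin{equation}
\label{eq:points}
(s,t)\in T\cR,\qquad (s,t)\equiv(s_0,t_0)\pmod M,
\end{equation}
the element $x=k(s\alpha+t\beta)$ satisfies~(a), and at the places above $S$
we have
\begin{equation}
\label{eq:near}
x_i\in N_{L_i/K_i}(u_i\,\cU_i),\qquad i=1,\ldots,r.
\end{equation}

In particular, the part of the ideal $(s\alpha_i+t\beta_i)$ above $S$ is a
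fixed ideal $\fb_i\subseteq\fa_i$. The remaining part
$(s\alpha_i+t\beta_i)\fb_i^{-1}$ is represented by the principal idele $x_i$
divided by its components above $S$. By~\eqref{eq:near}, it lies in
$N_{L_i/K_i}C_i$. Therefore $\Lambda^\sharp(s\alpha+t\beta)\gg1$ whenever
$N_{E/\Q}(s\alpha+t\beta)$ has no prime divisor $p\le z$ outside $S$.

Let $T=H^{1/(2n_*)}$, and let $\cT$ be the set of points~\eqref{eq:points}
with $\gcd(s,t)=1$. If the pair is $S$-coprime and $p\notin S$, then the form
$N_{E/\Q}(s\alpha+t\beta)$ is nonzero modulo $p$. So its zeros have density at
most $n/p<1$. By Lemma~\ref{lem:FL}, there are $\gg T^2(\log z)^{-n}$ sifted
points~\eqref{eq:points}, and $O(T^2/z)$ of them have $\gcd(s,t)>1$. Hence
$$
\sum_{(s,t)\in\cT}\Lambda^\sharp(s\alpha+t\beta)\gg T^2\cL^{-n}.
$$
By Lemma~\ref{lem:main} with $A=n+1$, for all but $o(H^{2r})$ of our pairs
there is $(s,t)\in\cT$ with $\Lambda(s\alpha+t\beta)>0$. This gives prime
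ideals $\fP_i\in C_i$ of prime norm such that $x_i$ generates
$N_{L_i/K_i}\fP_i$ away from $S$. So~(b) holds.

The condition $\fP_i\in C_i$ means that some $w_i\in L_i^*$ generates $\fP_i$
away from $S$ and lies in $u_i\cU_i$ above $S$. By~\eqref{eq:near}, the
quotient $x_i/N_{L_i/K_i}(w_i)$ is a unit of $K_i$ congruent to $1$ modulo
$q_1$. It is therefore an $[L_i:K_i]$th power, and so a norm. This proves~(c),
and $(ks,kt)$ is the required point.
\end{proof}

\begin{theorem}
\label{thm:W}
Let $L_1/K_1,\ldots,L_r/K_r$ be any extensions of number fields. The number of
pairs $(\alpha,\beta)\in\cP(\fa,H)$ for which~\eqref{eq:W} is soluble over
every completion of $\Q$, but not over $\Q$, is $o(H^{2r})$. The number of
pairs for which it is soluble over $\Q$ is $\gg H^{2r}$.
\end{theorem}

\begin{proof}
Let $S$ consist of $\infty$ and the primes $p\le P$, where $P$ is such that
$S$ is large. A prime ideal $\fp$ of $K_i$ divides $O(H/N\fp)$ of the possible
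nonzero values of $\alpha_i$, and the same holds for $\beta_i$. So the
proportion of pairs that are not $S$-coprime is $O(1/P)+o(1)$. By
Theorem~\ref{thm:approx}, the Hasse principle fails for $o(H^{2r})$ of the
other pairs. We let $P\to\infty$ and obtain the first claim.

Now fix $S$ and $e$. The condition that $\alpha\in E_v^{*e}$ for all $v\in S$
defines a nonempty open subset of $\Omega$. By the Chinese remainder theorem
and the tail estimate above, the $S$-coprime pairs have relative density
$\prod_i\prod_\fp(1-1/N\fp^2)>0$ in it, where $\fp$ runs through the primes of
$K_i$ not above $S$. To these pairs we apply Theorem~\ref{thm:approx} with
$(s_v,t_v)=(1,0)$.
\end{proof}

\subsection{Generalised Ch\^atelet varieties}

Let $L/\Q$ be a cyclic extension of degree $e\ge2$, and let $c\in\Q^*$. We
assume that $e\mid n$, which means that the fibre of~\eqref{eq:Chat} at
infinity is not degenerate. Let $X_\vf$ be a smooth projective
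compactification of~\eqref{eq:Chat}.

\begin{theorem}
\label{thm:Chat}
For all but $o(\#\cF(H))$ tuples $\vf\in\cF(H)$ the following holds. If
$X_\vf$ has an adelic point orthogonal to its Brauer group, then the
equation~\eqref{eq:Chat} has a solution with $t\in\Q$ and $w\in L$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:param}, we can fix $\fa$ and the signs in~\eqref{eq:param},
and count pairs instead of tuples. The pairs in question are $S$-coprime for
every large $S$. The main point is that the bad primes of $X_\vf$ can be as
large as a power of $H$, while Theorem~\ref{thm:approx} needs a fixed set $S$.

Let $\chi_v:\Q_v^*\to\Z/e\Z$ be the local components of the Artin map of $L$.
The kernel of $\chi_v$ is the group of local norms, and $\sum_v\chi_v(a)=0$
for $a\in\Q^*$. We call $(s,t)\in\Q_v^2$ a \emph{local point} if
$c\prod_iF_i(s,t)$ is a nonzero local norm. In this case we put
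$$
I_v(s,t)=\bigl(\chi_v(F_1(s,t)),\ldots,\chi_v(F_r(s,t))\bigr)\in(\Z/e\Z)^r .
$$

We use Harari's formal lemma~\cite[Corollaire~2.6.1]{Har}, see
also~\cite[Section~13.4]{CTSk}. Under our hypothesis, it gives an adelic point
of the open subvariety~\eqref{eq:Chat} that is orthogonal to any given finite
subgroup of the Brauer group of this subvariety. We take the subgroup
generated by the cyclic algebras $(L/\Q,f_i(t))$. This gives local points
$(s_v,t_v)$, primitive and with $I_v(s_v,t_v)=0$ for almost all $v$, such that
\begin{equation}
\label{eq:sum}
\sum_vI_v(s_v,t_v)=0 .
\end{equation}
We multiply all of them by one rational number, so that they become primitive
at every prime. This preserves~\eqref{eq:sum}, and they remain local points
since $e\mid n$.

Let $P_0\ge n$ exceed all primes which ramify in $L$ or in some $K_i$, or
which occur in $c$ or in some $N\fa_i$. For $i<j$ and $u\in\Z/e\Z$, we say
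that $p>P_0$ has \emph{type} $(i,j,u)$ if $\chi_p(p)=u$ and both $K_i$ and
$K_j$ embed in $\Q_p$. A prime may have several types. Let $\tau$ be the
number of types that occur. Let $\Gamma\subseteq(\Z/e\Z)^r$ be generated by
the corresponding vectors $u(\mathbf e_i-\mathbf e_j)$, where
$\mathbf e_1,\ldots,\mathbf e_r$ is the standard basis. Fix $\eps>0$.

We first show that the large primes contribute only elements of $\Gamma$. Over
$\overline\Q$, the $n$ linear factors of $F_1\cdots F_r$ are independent
coordinates on the space of pairs. So the pairs for which this form vanishes
identically or has a triple zero form a subvariety of codimension at least
$2$. By Ekedahl's sieve, in the form~\cite[Lemma~5.1]{Poo}, the integer points
that reduce into such a subvariety modulo some $p>P$ have upper density
tending to $0$ as $P\to\infty$. So there is $P_1\ge P_0$ such that, apart from
$O(\eps H^{2r})$ pairs, $F_1\cdots F_r$ is nonzero and has no triple zero
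modulo any $p>P_1$.

For such $p$, at most two of the values $F_i(s_p,t_p)$ are divisible by $p$.
Also, the entries of $I_p(s_p,t_p)$ add up to zero. So this vector vanishes,
unless exactly two values, with indices $i<j$, are divisible by $p$. In that
case $F_i$ and $F_j$ have simple zeros modulo $p$. By Hensel's lemma, $p$ has
type $(i,j,\chi_p(p))$, and $I_p(s_p,t_p)$ is a multiple of
$\chi_p(p)(\mathbf e_i-\mathbf e_j)$. Hence~\eqref{eq:sum} gives
\begin{equation}
\label{eq:Gamma}
I_\infty(s_\infty,t_\infty)+\sum_{p\le P_1}I_p(s_p,t_p)\in\Gamma .
\end{equation}

Next we produce every element of $\Gamma$ from bounded primes. Let $p>P_1$
have type $(i,j,u)$. Fix embeddings of $K_i$ and $K_j$ in $\Q_p$, and let
$\ell_i$ and $\ell_j$ be the images of $s\alpha_i+t\beta_i$ and
$s\alpha_j+t\beta_j$. We call $p$ \emph{useful} for this type if the following
conditions hold: both linear forms are primitive, their determinant has
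valuation exactly $1$, and $F_1\cdots F_r/(\ell_i\ell_j)$ does not vanish at
their common zero modulo $p$. For a useful $p$, choose a primitive point at
which $\ell_j$ has valuation $2e-1$. Then $\ell_i$ has valuation $1$ there.
This is a local point, and $I_p=u(\mathbf e_i-\mathbf e_j)$.

Being useful is a condition on $(\alpha,\beta)$ modulo $p^2$, of density
$1/p+O(1/p^2)$. These conditions are independent for distinct primes. By the
Chebotarev theorem, $\sum1/p$ diverges over the primes of any type that
occurs. So there is $P_2>P_1$ such that, apart from $O(\eps H^{2r})$ pairs,
each type has at least $e\tau$ useful primes in $(P_1,P_2]$. Every element of
$\Gamma$ is then a sum of vectors $I_p$ at distinct useful primes. At each of
the other primes in $(P_1,P_2]$ we can choose a point where all $F_i$ are
units, since $p>n$.

Let $S$ consist of $\infty$ and the primes $p\le P_2$. By~\eqref{eq:Gamma}, we
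can now change the local points at the primes in $(P_1,P_2]$ so that
$$
\sum_{v\in S}I_v(s_v,t_v)=0 .
$$

We finish by the reciprocity argument of Colliot-Th\'el\`ene and
Sansuc~\cite{CTS}. We apply Theorem~\ref{thm:approx} with $L_i=K_i$ and
$q_1=1$. Apart from $o(H^{2r})$ pairs, we obtain $s,t\in\Q$, $s\ne0$, such
that $F_i(s,t)/F_i(s_v,t_v)$ is an $e$th power in $\Q_v$ for all $v\in S$, and
$F_i(s,t)$ is an $S$-unit times a prime $p_i\notin S$. Then
$$
\chi_{p_i}(p_i)=-\sum_{v\in S}\chi_v(F_i(s,t))=0,\qquad i=1,\ldots,r.
$$
So $c\prod_iF_i(s,t)$ is a local norm everywhere. By the Hasse norm theorem it
is a norm from $L$. We divide it by the norm $s^n$ and obtain a solution
of~\eqref{eq:Chat}. The exceptional pairs have upper density $O(\eps)$, and we
let $\eps\to0$.
\end{proof}

The case $e=2$ concerns conic bundles.

\begin{cor}
\label{cor:conic}
Let $n$ be even and let $a\in\Q^*$ be a nonsquare. For all but $o(\#\cF(H))$
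tuples $\vf\in\cF(H)$, the Brauer--Manin obstruction is the only obstruction
to the Hasse principle for the smooth projective models of the surface
$$
x^2-ay^2=c\,f_1(t)\cdots f_r(t).
$$
\end{cor}

\section{Comments}

All our theorems are statements about almost all members of a family, and they
say nothing about an individual polynomial or variety. The implied constants
depend on the fields and are ineffective, because of Siegel's theorem.
Theorem~\ref{thm:approx} gives approximation only at a fixed set of places and
modulo fixed powers. So we do not obtain weak approximation for the varieties
in Theorems~\ref{thm:W} and~\ref{thm:Chat}.

We have not tried to compute the exponent $\delta$ in Theorem~\ref{thm:poly}.
The points $\alpha+t\beta$ with $t\sim T$ typically stay in a cone of aperture
about $1/T$, so the range of $T$ depends on what is known about primes in
narrow cones. There is no such restriction for binary forms, which explains
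the wider range in Theorem~\ref{thm:form}. For one form of degree $n\ge3$, the
natural limit of our approach is $T=H^{1/(n-2)}$. Beyond it, the $O(H^2T^2)$
points $s\alpha+t\beta$ are too few to cover the box in which they lie, whose
volume is of order $HT^n$.

Lemma~\ref{lem:lines} needs both $\alpha$ and $\beta$ to vary. Monic
polynomials correspond to $\beta=1$, so that all the lines are parallel. It
would be interesting to prove an analogue of Theorem~\ref{thm:poly} for the
minimal polynomials of the algebraic integers in a fixed field of arbitrary
degree.

\begin{thebibliography}{99}

\bibitem{AW} N. Achenjang and K. Woo, `Prime values of linear forms and a
quadratic form: one proof and two arithmetic applications', {\it Preprint},
2026, arXiv:2611.16062.

\bibitem{BH} P. T. Bateman and R. A. Horn, `A heuristic asymptotic formula
concerning the distribution of prime numbers', {\it Math. Comp.}, {\bf 16}
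(1962), 363--367.

\bibitem{BM} T. D. Browning and L. Matthiesen, `Norm forms for arbitrary
number fields as products of linear polynomials', {\it Ann. Sci. \'Ec. Norm.
Sup\'er.}, {\bf 50} (2017), 1383--1446.

\bibitem{BST} T. D. Browning, E. Sofos and J. Ter\"av\"ainen, `Bateman--Horn,
polynomial Chowla and the Hasse principle with probability 1', {\it Preprint},
2022, arXiv:2212.10373.

\bibitem{Chev} C. Chevalley, `Deux th\'eor\`emes d'arithm\'etique', {\it J.
Math. Soc. Japan}, {\bf 3} (1951), 36--44.

\bibitem{Col} M. D. Coleman, `A zero-free region for the Hecke
$L$-functions', {\it Mathematika}, {\bf 37} (1990), 287--304.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, `Points rationnels sur les
fibrations', {\it Higher dimensional varieties and rational points},
Springer, Berlin, 2003, 171--221.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, `Sur le principe de
Hasse et l'approximation faible, et sur une hypoth\`ese de Schinzel', {\it
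Acta Arith.}, {\bf 41} (1982), 33--53.

\bibitem{CTSSD} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and
P. Swinnerton-Dyer, `Intersections of two quadrics and Ch\^atelet surfaces, I,
II', {\it J. Reine Angew. Math.}, {\bf 373} (1987), 37--107, and {\bf 374}
(1987), 72--168.

\bibitem{CTSk} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, {\it The
Brauer--Grothendieck group}, Springer, Cham, 2021.

\bibitem{Diao} Y. Diao, `Liouville function, von Mangoldt function and norm
forms at random binary forms', {\it Preprint}, 2025.

\bibitem{Duke} W. Duke, `Some problems in multidimensional analytic number
theory', {\it Acta Arith.}, {\bf 52} (1989), 203--228.

\bibitem{FS} C. Frei and E. Sofos, `Random conic bundle surfaces satisfy the
Hasse principle', {\it Preprint}, 2026, arXiv:2604.07047.

\bibitem{Gal} P. X. Gallagher, `The large sieve and probabilistic Galois
theory', {\it Proc. Sympos. Pure Math.}, vol.~24, Amer. Math. Soc., 1973,
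91--101.

\bibitem{Har} D. Harari, `M\'ethode des fibrations et obstruction de Manin',
{\it Duke Math. J.}, {\bf 75} (1994), 221--260.

\bibitem{HWW} Y. Harpaz, D. Wei and O. Wittenberg, `Rational points on
fibrations with few non-split fibres', {\it J. Reine Angew. Math.}, {\bf 791}
(2022), 89--133.

\bibitem{HW} Y. Harpaz and O. Wittenberg, `On the fibration method for
zero-cycles and rational points', {\it Ann. of Math.}, {\bf 183} (2016),
229--295.

\bibitem{HBM} D. R. Heath-Brown and B. Z. Moroz, `Primes represented by binary
cubic forms', {\it Proc. London Math. Soc.}, {\bf 84} (2002), 257--288.

\bibitem{Hux} M. N. Huxley, `The large sieve inequality for algebraic number
fields', {\it Mathematika}, {\bf 15} (1968), 178--187.

\bibitem{IK} H. Iwaniec and E. Kowalski, {\it Analytic number theory}, Amer.
Math. Soc., Providence, RI, 2004.

\bibitem{Mit} T. Mitsui, `Generalized prime number theorem', {\it Japan. J.
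Math.}, {\bf 26} (1956), 1--42.

\bibitem{Poo} B. Poonen, `Squarefree values of multivariable polynomials',
{\it Duke Math. J.}, {\bf 118} (2003), 353--373.

\bibitem{Sch} S. H. Schanuel, `Heights in number fields', {\it Bull. Soc.
Math. France}, {\bf 107} (1979), 433--449.

\bibitem{SS} A. N. Skorobogatov and E. Sofos, `Schinzel Hypothesis on average
and rational points', {\it Invent. Math.}, {\bf 231} (2023), 673--739.

\bibitem{Tate} J. Tate, `Fourier analysis in number fields and Hecke's
zeta-functions', {\it Algebraic number theory} (J. W. S. Cassels and
A. Fr\"ohlich, eds.), Academic Press, London, 1967, 305--347.

\bibitem{TZ} J. Thorner and A. Zaman, `An unconditional $\mathrm{GL}_n$ large
sieve', {\it Adv. Math.}, {\bf 378} (2021), Art.~107529.

\bibitem{Zhao} L. Zhao, `An improvement of a large sieve inequality in high
dimensions', {\it Mathematika}, {\bf 52} (2005), 93--100.

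\end{thebibliography}

\end{document}
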